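\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Haef}{\mathcal{H}}
\newcommand{\BG}{B\Gamma}
\newcommand{\FG}{\overline{B\Gamma}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Haefliger stacks of finite differentiability]{Homotopy types of Haefliger stacks\\ of finite differentiability}
\author{Claude}
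\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\BG^r_n$ be the classifying space of the Haefliger stack of codimension $n$ and class $C^r$. We prove that for $2\le r<s\le\infty$ the map $\BG^s_n\to\BG^r_n$ is never a weak equivalence: on every homotopy group of degree at least $2n+1$, its cokernel has the rank of the continuum. In particular, there are $C^r$ foliations of tori which are not cobordant to any smoother foliation. The new classes are invisible to the secondary characteristic classes. It follows that, for every finite $r\ge2$, the Godbillon--Vey number does not classify $C^r$ foliations of $3$-manifolds up to cobordism, and the framed Haefliger space of codimension one is not a $K(\R,3)$.
\end{abstract}

\maketitle

% ----------------------------------------------------------------
\section{Introduction}

Every topological stack has a functorial weak homotopy type, represented by its classifying space \cite{Noohi}. The underlying construction is due to Haefliger \cite{Haefliger}, whose main example was the stack $\Haef^r_n$ presented by the groupoid of germs of $C^r$ diffeomorphisms of $\R^n$. A $C^r$ foliation of codimension $n$ on a manifold $M$ gives a morphism $M\to\Haef^r_n$. By theorems of Haefliger and Thurston \cite{Haefliger,ThHigh,ThOne}, existence and classification problems for foliations become homotopy problems about the classifying space $\BG^r_n$ of this stack.

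Write $\FG^r_n$ for the homotopy fiber of the normal bundle map $\BG^r_n\to BO(n)$. Tsuboi proved that $\FG^1_n$ is contractible \cite{TsC1}. Mather and Thurston proved that $\FG^r_n$ is $(n+1)$-connected for $r\neq n+1$ \cite{Mather,ThDiff}, and the Haefliger--Thurston conjecture asserts that it is $2n$-connected. For $r\ge2$, the Godbillon--Vey class shows that it is not $(2n+1)$-connected. In codimension one, this class maps $\pi_3(\FG^r_1)$ onto $\R$ \cite{ThGV}.

For $r\ge 2$, the secondary characteristic classes, together with the invariants built from them \cite{Morita}, have been the only means of detecting homotopy in $\FG^r_n$; see \cite[\S2]{Nariman}. They do not distinguish one value of $r\ge2$ from another. This leaves two basic questions. Are the stacks $\Haef^r_n$, $r\ge2$, all weakly equivalent under the natural morphisms? And do the secondary classes see everything? In codimension one, the second is the well-known question of whether the Godbillon--Vey number is a complete cobordism invariant in dimension three and, more strongly, whether $\FG^r_1$ is a $K(\R,3)$; see \cite{Ghys,Morita,KMM}. It is most often asked for $r=\infty$.

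We answer both questions in the negative for every finite $r\ge2$. Non-integer values of $r$ are allowed and refer to H\"older classes.

\begin{thm}\label{T:main}
Let $n\ge1$ and $2\le r<s\le\infty$. For every $k\ge2n+1$, the cokernel of
$$\pi_k(\BG^s_n)\to\pi_k(\BG^r_n)$$
contains a free abelian group of rank $2^{\aleph_0}$. The same holds with $H_k$ in place of $\pi_k$, and with $\FG$ in place of $\BG$. In particular, $\Haef^s_n\to\Haef^r_n$ is not a weak equivalence.
\end{thm}

The classes come from explicit foliations. A $C^r$ foliation $\F$ of codimension $n$ on a closed oriented $k$-manifold has a class $[\F]\in H_k(\BG^r_n)$, which is an invariant of oriented foliated cobordism. Let
$$I\subseteq H_k(\BG^r_n)$$
be the union, over all $s>r$, of the images of $H_k(\BG^s_n)$.

\begin{thm}\label{T:tori}
Let $n\ge1$, $2\le r<\infty$ and $k\ge2n+1$. There is a continuous family of $C^r$ foliations $\F_\omega$ of codimension $n$ on the torus $T^k$, indexed by a Cantor set $\Omega$, with the following properties.
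\begin{itemize}
\item[$\mathbf{1.}$] As $\omega$ ranges over a suitable Cantor subset of $\Omega$, the classes $[\F_\omega]$ are linearly independent modulo $I$.
\item[$\mathbf{2.}$] Every $[\F_\omega]$ is in the image of the Hurewicz map.
\item[$\mathbf{3.}$] We have $[\F_\omega]=0$ for a dense set of $\omega$. All secondary characteristic numbers of all the $\F_\omega$ vanish.
\item[$\mathbf{4.}$] Every $\F_\omega$ is null-cobordant in class $C^{(r+1)/2}$.
\end{itemize}
\end{thm}

Thus there are $C^r$ foliations which are not cobordant to any $C^{r+\varepsilon}$ foliation. There are also $C^3$ foliations which bound in class $C^2$ but not in class $C^3$. In codimension one we obtain the following.

\begin{cor}\label{C:GV}
Let $2\le r<\infty$. The kernel of the Godbillon--Vey homomorphism $\pi_3(\FG^r_1)\to\R$ has uncountable rank, and so has $\pi_k(\FG^r_1)$ for every $k\ge4$.
\end{cor}

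In $\S$\ref{S:Consequences} we show that no countable collection of Borel measurable characteristic numbers, secondary or otherwise, classifies $C^r$ foliations up to cobordism. We also give applications to foliations of arbitrary closed oriented manifolds and to the homology of diffeomorphism groups.

Obstructions to raising differentiability are known for conjugacy classes of diffeomorphisms \cite{Harrison} and for finitely generated groups \cite{KK,ENB}. Cobordism is a much coarser relation, since a cobordism may bring in arbitrary new holonomy. The closest precedents for our results seem to be Mather's homomorphism from the group of $C^{1+\mathrm{bv}}$ diffeomorphisms to $\R$ \cite{MatherIII}, which vanishes on $C^2$ diffeomorphisms, and Tsuboi's sufficient conditions for a foliated circle bundle over $T^2$ to bound \cite{TsTori}.

Here is the idea of the proof for $n=1$ and $k=3$. Divide an interval into a large number $S$ of cells. Distribute the cells between two diffeomorphisms, each of which has a small bump in its own cells. The two diffeomorphisms commute, so each of the $2^S$ distributions defines a foliated $3$-torus. Each of these is null-homologous. Suppose that they all bound chains of bounded complexity and bounded $C^r$ norm. At a resolution slightly coarser than the cells there are only $e^{o(S)}$ such chains. So two very different distributions bound nearly equal chains. Now apply the Godbillon--Vey formula to the {\em difference} of the two chains. The result is almost a cocycle, so it is small on the boundary. On the other hand, its value on the boundary counts the cells where the two distributions differ. This contradiction shows that the fillings cannot be bounded, and infinitely many such blocks together give a torus which does not bound.

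The counting step is in the spirit of the entropy arguments of Vitushkin and Kolmogorov on superpositions of $C^r$ functions; see \cite{KT}. The use of a multilinear form on variations of a cycle is modeled on Mumford's theorem on zero-cycles \cite{Mumford}. The form itself is adapted from the Bott--Thurston cocycle \cite{Bott}. The argument needs $r<\infty$ and $k\ge2n+1$. We make no claim about $\BG^\infty_n$ itself, or about the Haefliger--Thurston conjecture.

\tableofcontents

% ----------------------------------------------------------------
\section{Notation and conventions}\label{S:Notation}

We fix an integer $n\ge1$, a real number $r\ge2$ and an integer $k\ge2n+1$. We set
$$m=k-n,\qquad \delta=m(r-1)-n.$$
Thus $m\ge n+1\ge2$ and $\delta\ge1$. Homology has integer coefficients, and homology of a group always means that of the discrete group.

We write $T=\R^n/\Z^n$. If $\rho$ is not an integer, a map is of class $C^\rho$ if its derivatives of order $\lfloor\rho\rfloor$ are locally H\"older of exponent $\rho-\lfloor\rho\rfloor$. The derivative of $g\in\Diff^\rho(T)$ is a matrix-valued function on $T$, and we put
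$$\|g\|_\rho=\|Dg\|_{C^{\rho-1}}+\|(Dg)^{-1}\|_{C^0},\qquad \lambda(g)=\log|\det Dg|.$$
The chain rule gives $\lambda(g_2g_1)=\lambda(g_1)+\lambda(g_2)\circ g_1$.

For $C^1$ functions $f_1,\dots,f_m$ on an $n$-manifold, we consider the $n$-form
$$W(f_1,\dots,f_m)=f_1\cdots f_{m-n}\;df_{m-n+1}\wedge\dots\wedge df_m.$$
It is multilinear in the $f_i$ and commutes with pull-back.

% ----------------------------------------------------------------
\section{Chains on the Haefliger stack}\label{S:Chains}

The weak homotopy type of a topological stack can be computed from any groupoid presentation \cite[\S\S6, 8]{Noohi}. It is that of the fat realization of the nerve of the groupoid \cite[\S3]{Carchedi}. We present $\Haef^\rho_n$ by the groupoid $\Gamma^\rho$ of germs of $C^\rho$ diffeomorphisms of $T$, with its \'etale topology. We write $B$ for the fat realization of the nerve, and from now on we usually drop the index $n$ from $\BG^\rho_n$.

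The homology of $\BG^\rho$ is the total homology of the double complex of singular chains on the spaces $N_p\Gamma^\rho$ of $p$ composable arrows \cite[Proposition 5.15]{Dupont}. We will use a smaller double complex.

\begin{defn}\label{D:symbol}
A {\bf $(p,q)$-symbol} of class $C^\rho$ is an expression
$$e=(\sigma;g_1,\dots,g_p),$$
where $\sigma\colon\Delta^q\to T$ is a $C^1$ map and the {\em entries} $g_i$ belong to $\Diff^\rho(T)$. The {\em traces} of $e$ are the maps
$$\sigma_i=g_{i-1}\cdots g_1\sigma,\qquad 1\le i\le p.$$
The symbol $e$ {\em represents} the singular simplex of $N_p\Gamma^\rho$ which sends $t\in\Delta^q$ to the sequence of germs of $g_i$ at $\sigma_i(t)$. For $p=0$, it represents $\sigma$.
\end{defn}

Two symbols represent the same singular simplex if and only if they have the same $\sigma$ and, for every $i$, their $i$-th entries agree on a neighborhood of the image of $\sigma_i$.

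The face maps of the nerve lift to symbols:
\begin{align*}
d_0e&=(g_1\sigma;g_2,\dots,g_p),\\
d_ie&=(\sigma;g_1,\dots,g_{i+1}g_i,\dots,g_p)\qquad(0<i<p),\\
d_pe&=(\sigma;g_1,\dots,g_{p-1}).
\end{align*}
Put $\partial'=\sum(-1)^id_i$, and let $\partial''$ be the singular boundary in the variable $\sigma$. Let $C^\rho_{p,q}$ be the free abelian group on those singular simplices which are represented by $(p,q)$-symbols of class $C^\rho$.

\begin{lem}\label{L:chains}
The total homology of $(C^\rho_{*,*},\partial',\partial'')$ is $H_*(\BG^\rho)$, naturally in $\rho$.
\end{lem}

\begin{proof}
Fix $p$. Each $p$-tuple of diffeomorphisms defines a section of the local homeomorphism $N_p\Gamma^\rho\to T$. The images of these sections form an open cover, because every germ extends to a diffeomorphism of $T$. The complex $C^\rho_{p,*}$ consists of the $C^1$ chains which are small with respect to this cover.

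Every finite intersection of members of the cover is identified with an open subset of $T$, and there $C^1$ chains compute singular homology. By the Mayer--Vietoris spectral sequence and the theorem on small simplices, $C^\rho_{p,*}$ is therefore quasi-isomorphic to the singular complex of $N_p\Gamma^\rho$. This holds for every $p$, and the lemma follows.
\end{proof}

% ----------------------------------------------------------------
\section{A Cantor set of foliated tori}\label{S:Tori}

\subsection{Local models}\label{SS:models}

The functions and vector fields in this subsection are smooth, with compact support in $(0,1)^n$.

Choose a function $\psi$ with $\int\psi\neq0$. Let $v=\psi\,\partial_1$, and let $v'$ be a vector field equal to $\partial_1$ near the support of $\psi$. Choose vector fields $u_2,\dots,u_m$ such that, near the support of $\psi$,
$$(\dv u_2,\dots,\dv u_m)=(\underbrace{1,\dots,1}_{m-n-1},\,x_1^3,\,x_2,\dots,x_n).$$
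For $0<t\le1$, define diffeomorphisms of the cube by
$$\phi_{1,t}=\big[\exp(\sqrt t\,v),\,\exp(\sqrt t\,v')\big],\qquad \phi_{i,t}=\exp(tu_i)\quad(2\le i\le m).$$
In every $C^l$ norm we have
\begin{equation}\label{E:model}
\phi_{i,t}=\id+\,tu_i+O(t^{3/2}),\qquad 1\le i\le m,
\end{equation}
where $u_1=\pm(\partial_1\psi)\,\partial_1$. The choices have been made so that
\begin{equation}\label{E:gamma}
\gamma:=\int W(\dv u_1,\dots,\dv u_m)=\pm\int 3x_1^2\,\partial_1^2\psi\,dx=\pm6\int\psi\,dx\neq0.
\end{equation}

\subsection{Construction of the foliations}\label{SS:construction}

For $j\ge2$, the $j$-th {\em block} is the cube $[2^{-j},2^{1-j}]^n\subset T$. Put
$$\ell_j=2^{-j^2},\qquad S_j=2^{n(j^2-j)},\qquad t_j=2^{-j}\ell_j^{\,r-1}.$$
Divide the $j$-th block into $S_j$ cubes of side $\ell_j$, called {\em cells}. Each cell is identified with the unit cube by a homothety.

Let $\Omega$ be the set of all labelings of the cells by elements of $\{0,1,\dots,m\}$, with the product topology. It is a Cantor set. For $\omega\in\Omega$ and $1\le i\le m$, define $F_i=F_i(\omega)\colon T\to T$ as follows. On each cell of the $j$-th block which has label $i$, it is $\phi_{i,t_j}$. Everywhere else it is the identity.

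By \eqref{E:model}, the part of $F_i-\id$ in the $j$-th block has $C^r$ norm
$$O(t_j\ell_j^{\,1-r})=O(2^{-j}).$$
Hence $F_i$ is a $C^r$ diffeomorphism, and it depends continuously on $\omega$. The $F_i$ move disjoint sets of points, so they define an action of $\Z^m$ on $T$.

Let $\F_\omega$ be the suspension of this action. It can be written as a foliation of the fixed torus $T^k=T^m\times T$. Choose a smooth $\chi\colon[0,1]\to[0,1]$ which is $0$ near $0$ and $1$ near $1$. Define $F_i^\theta$ in the same way as $F_i$, with $\chi(\theta)^2t_j$ in place of $t_j$. On $[0,1]^m\times T$, the leaves of $\F_\omega$ are the graphs of the maps
$$(\theta_1,\dots,\theta_m)\mapsto F_1^{\theta_1}\cdots F_m^{\theta_m}(x),\qquad x\in T.$$

\subsection{Their homology classes}

The torus $T^k$ is a classifying space for the action groupoid $\Z^m\ltimes T$. The classifying map of $\F_\omega$ is induced by the morphism $\Z^m\ltimes T\to\Gamma^r$ which takes germs. Fix a smooth singular cycle $\kappa$ representing the fundamental class of $T$, and consider the sum of $(m,n)$-symbols
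$$Z(\omega)=\sum_{\pi\in\mathfrak S_m}\sgn(\pi)\,\big(\kappa;F_{\pi(1)},\dots,F_{\pi(m)}\big).$$

\begin{lem}\label{L:cycle}
For a suitable orientation of $T^k$, the class $[\F_\omega]$ is represented by a cycle whose component in $C^r_{m,n}$ is $Z(\omega)$.
\end{lem}

\begin{proof}
The homology of $T^k$ is computed by the double complex of symbols with entries in $\Z^m$. In this complex $\partial''Z(\omega)=0$. Moreover, $\partial'Z(\omega)$ is a $\partial''$-boundary, since the alternating sum is a cycle of the group $\Z^m$ and this group acts trivially on $H_n(T)$. As $H_q(T)=0$ for $q>n$, we can complete $Z(\omega)$ to a total cycle by adding terms of bidegrees $(m-i,n+i)$ with $i\ge1$.

This cycle represents a generator of $H_m(\Z^m;H_n(T))=H_k(T^k)$. Now map it to $C^r_{*,*}$.
\end{proof}

\begin{prop}\label{P:easy}
The foliations $\F_\omega$ have the following properties.
\begin{itemize}
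\item[$\mathbf{1.}$] The class $[\F_\omega]$ does not change if finitely many labels are changed. It is zero if only finitely many labels are nonzero.
\item[$\mathbf{2.}$] The class $[\F_\omega]$ is in the image of $\pi_k(\BG^r)$.
\item[$\mathbf{3.}$] The foliation $\F_\omega$ is null-cobordant in class $C^{(r+1)/2}$.
\end{itemize}
\end{prop}

\begin{proof}
Let $BT\subset\BG^r$ be the realization of the subgroupoid of identities. It is homotopy equivalent to $T$. Since $k\ge n+2$, we have $H_k(\BG^r)=H_k(\BG^r,BT)$.

Let $Q\subset T$ be a closed cube, or the closure of its complement. Assume that $Q$ is invariant and that $\Z^m$ acts trivially near $\partial Q$. Taking germs gives a map of pairs
\begin{equation}\label{E:pairs}
\big(B(\Z^m\ltimes Q),\,B(\Z^m\ltimes\partial Q)\big)\to(\BG^r,BQ)\subset(\BG^r,BT).
\end{equation}
The image of the relative fundamental class is an element $[\F_\omega]_Q\in H_k(\BG^r)$, which depends only on the action on $Q$. The elements attached to $Q$ and to the closure of its complement add up to $[\F_\omega]$.

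Suppose that at most one of the $F_i$ is nontrivial on $Q$. Then \eqref{E:pairs} factors through the corresponding pair for an action of $\Z$. That pair has dimension $n+1<k$ up to homotopy, so $[\F_\omega]_Q=0$. This applies to every cell, so a single label can be changed without changing $[\F_\omega]$. It also shows that the zero labeling has class zero. This proves (1).

For (2), take $Q=[-\frac18,\frac58]^n$, which contains all the blocks in its interior. Then $[\F_\omega]=[\F_\omega]_Q$. The source of \eqref{E:pairs} is homotopy equivalent to $(T^m\times Q,T^m\times\partial Q)$, and $BQ$ is contractible. So $[\F_\omega]$ comes from the homology of
$$(T^m\times Q)/(T^m\times\partial Q)=\Sigma^n(T^m_+).$$
This space is homotopy equivalent to a wedge of spheres, and (2) follows.

For (3), define $P$ and $P'$ in the same way as $F_1$, using $\exp(\sqrt{t_j}\,v)$ and $\exp(\sqrt{t_j}\,v')$ in place of $\phi_{1,t_j}$. With $\rho=(r+1)/2$ we have $\sqrt{t_j}\,\ell_j^{\,1-\rho}=2^{-j/2}$, so $P$ and $P'$ are $C^\rho$ diffeomorphisms. They commute with $F_2,\dots,F_m$, and $F_1=[P,P']$. Hence the foliated bundle $\F_\omega$ over $S^1\times T^{m-1}$ extends over the product of a one-holed torus with $T^{m-1}$.
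\end{proof}

% ----------------------------------------------------------------
\section{An approximate cocycle}\label{S:Cocycle}

In this section we construct a cochain which compares $m+1$ chains with one another. It is nearly a cocycle when the chains are close.

\subsection{Definition and estimates}

We write elements of the group $\Diff^r(T)^{m+1}$ as $\bg=(g^0,\dots,g^m)$, and we let this group act on $T$ through $g^0$. A {\em multisymbol} is an expression $(\sigma;\bg_1,\dots,\bg_p)$ with entries in this group. Its faces and boundaries are defined by the formulas of $\S$\ref{S:Chains}. For $1\le a\le m$, put
$$\lambda_a(\bg)=\lambda(g^a)-\lambda(g^0).$$

\begin{defn}\label{D:Phi}
For an $(m,n)$-multisymbol, we define
$$\Phi(\sigma;\bg_1,\dots,\bg_m)=\int_\sigma W\big(\lambda_1(\bg_1)\circ G_0,\ \lambda_2(\bg_2)\circ G_1,\ \dots,\ \lambda_m(\bg_m)\circ G_{m-1}\big),$$
where $G_0=\id$ and $G_i=g^0_i\cdots g^0_1$. We extend $\Phi$ linearly to formal sums.
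\end{defn}

\begin{defn}\label{D:close}
Let $\rho\ge2$, $K\ge1$ and $0<h<\frac12$. Two diffeomorphisms $g,g'$ are {\bf $(\rho,h)$-close}, with constant $K$, if $\|g\|_2,\|g'\|_2\le K$ and the inequalities
$$\dist(g,g')\le Kh^\rho,\qquad |Dg-Dg'|\le Kh^{\rho-1},\qquad |D^2g-D^2g'|\le Kh^{\rho-2}$$
hold everywhere on $T$. A multisymbol $(\sigma;\bg_1,\dots,\bg_p)$ is {\bf $(\rho,h)$-thin}, with constant $K$, if $|D\sigma|\le K$ and every $g_i^a$ is $(\rho,h)$-close to $g_i^0$ with constant $K$.
\end{defn}

The extra factor of $h$ in the last part of the following proposition is the key estimate.

\begin{prop}\label{P:cocycle}
There is a constant $C$, depending only on $K$, $m$ and $n$, for which the following hold.
\begin{itemize}
\item[$\mathbf{1.}$] If $e$ is any $(m,n+1)$-multisymbol, then $\Phi(\partial''e)=0$.
\item[$\mathbf{2.}$] If $e$ is a $(\rho,h)$-thin $(m,n)$-multisymbol, then $|\Phi(e)|\le Ch^{m(\rho-1)-n}$.
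\item[$\mathbf{3.}$] If $e$ is an $(r,h)$-thin $(m+1,n)$-multisymbol, then $|\Phi(\partial'e)|\le Ch^{\delta+1}$.
\end{itemize}
\end{prop}

\begin{proof}
Stokes' formula holds on a simplex for forms $f_0\,df_1\wedge\dots\wedge df_q$ with all $f_i$ of class $C^1$, by smooth approximation. This proves (1), since every $(n+1)$-form on $T$ vanishes.

If $\bg$ is an entry of a $(\rho,h)$-thin multisymbol, then
\begin{equation}\label{E:size}
|\lambda_a(\bg)|\le Ch^{\rho-1},\qquad |d\lambda_a(\bg)|\le Ch^{\rho-2}.
\end{equation}
Composition with $G_i$ changes only the constant. This proves (2).

For (3), let $e=(\sigma;\bg_1,\dots,\bg_{m+1})$ and put $f_{a,i}=\lambda_a(\bg_i)\circ G_{i-1}$. For $0\le i\le m$, put
$$W_i=W(f_{1,1},\dots,f_{i,i},\ f_{i+1,i+2},\dots,f_{m,m+1}).$$
Then $\Phi(d_0e)=\int_\sigma W_0$ and $\Phi(d_{m+1}e)=\int_\sigma W_m$. For $1\le i\le m$, the chain rule gives
$$\lambda_i(\bg_{i+1}\bg_i)\circ G_{i-1}=f_{i,i}+f_{i,i+1}+E_i,$$
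where
$$E_i=\big(\lambda(g^i_{i+1})\circ g^i_i-\lambda(g^i_{i+1})\circ g^0_i\big)\circ G_{i-1}.$$
Therefore $\Phi(d_ie)=\int_\sigma(W_i+W_{i-1}+V_i)$, where $V_i$ is obtained from $W_i$ by replacing its $i$-th argument with $E_i$. The terms $W_i$ cancel in the alternating sum, and we are left with
$$\Phi(\partial'e)=\sum_{i=1}^m(-1)^i\int_\sigma V_i.$$

The function $\lambda(g^i_{i+1})$ has Lipschitz constant at most $C$, so $|E_i|\le Ch^r$. The other arguments of $V_i$ satisfy \eqref{E:size} with $\rho=r$. If $i\le m-n$, then $E_i$ is not differentiated, and
$$|V_i|\le Ch^{r}\,h^{(m-1)(r-1)-n}=Ch^{\delta+1}.$$
If $i>m-n$, write $V_i=\pm\varphi\,dE_i\wedge\beta$. Here $\varphi$ is the product of the first $m-n$ arguments, and $\beta$ is the wedge product of the other $n-1$ differentials. By Stokes' formula,
$$\int_\sigma\varphi\,dE_i\wedge\beta=\int_{\partial\sigma}E_i\,\varphi\,\beta-\int_\sigma E_i\,d\varphi\wedge\beta.$$
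The two terms on the right are $O(h^{\delta+2})$ and $O(h^{\delta+1})$. This proves (3).
\end{proof}

\subsection{The value on the tori}

Let $\omega^0,\dots,\omega^m\in\Omega$, and put $\mathbf F_i=(F_i(\omega^0),\dots,F_i(\omega^m))$. Replacing $F_i$ by $\mathbf F_i$ in the formula for $Z(\omega)$, we obtain a sum of multisymbols $Z(\omega^0,\dots,\omega^m)$.

For labels $x^0,\dots,x^m\in\{0,\dots,m\}$, define
\begin{multline*}
\Psi(x^0,\dots,x^m)\\
=\sum_{\pi\in\mathfrak S_m}\sgn(\pi)\prod_{a=1}^m\big(\mathbf 1_{x^a=\pi(a)}-\mathbf 1_{x^0=\pi(a)}\big)\int W(\dv u_{\pi(1)},\dots,\dv u_{\pi(m)}).
\end{multline*}
We need only two properties of $\Psi$:
\begin{itemize}
\item[$\mathbf{P1.}$] $\Psi(0,1,\dots,m)=\gamma\neq0$;
\item[$\mathbf{P2.}$] $\Psi(x^0,\dots,x^m)=0$ if only one of the $x^a$ is nonzero.
\end{itemize}
In ($\mathbf{P1}$) only the identity permutation contributes, and we use \eqref{E:gamma}. In ($\mathbf{P2}$), let $i$ be the nonzero label. Since $m\ge2$, each product has a factor with $\pi(a)\neq i$, and this factor is zero.

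\begin{lem}\label{L:value}
Suppose that $\omega^0,\dots,\omega^m$ agree on all blocks before the $j$-th. Then
$$\Phi\big(Z(\omega^0,\dots,\omega^m)\big)=t_j^m\sum_c\Psi\big(\omega^0(c),\dots,\omega^m(c)\big)+o(S_jt_j^m),$$
where $c$ runs over the cells of the $j$-th block. The error term is uniform in the $\omega^a$ as $j\to\infty$.
\end{lem}

\begin{proof}
The left side is the integral of an $n$-form over $T$. All the diffeomorphisms involved preserve every cell and have derivative equal to the identity outside the cells. So the integral is a sum of contributions of cells. A cell on which the $\omega^a$ agree contributes zero.

Neither $\lambda$ nor the integral of $W$ is affected by a homothety. We may therefore compute the contribution of a cell $c$ of the $l$-th block in the unit cube. By \eqref{E:model}, we have there
$$\lambda_a(\mathbf F_i)=t_l\big(\mathbf 1_{\omega^a(c)=i}-\mathbf 1_{\omega^0(c)=i}\big)\dv u_i+O(t_l^{3/2})$$
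in the $C^1$ norm. This remains true after composition with the maps $G$ of Definition \ref{D:Phi}, which are $\id+O(t_l)$ in the $C^1$ norm. So the contribution of $c$ is
$$t_l^m\Big(\Psi\big(\omega^0(c),\dots,\omega^m(c)\big)+O(t_l^{1/2})\Big).$$
Finally,
\begin{equation}\label{E:signal}
S_lt_l^m=2^{-kl}\ell_l^{\,\delta}.
\end{equation}
Since $\delta\ge1$, the blocks with $l>j$ contribute $o(S_jt_j^m)$ in total.
\end{proof}

% ----------------------------------------------------------------
\section{Two counting lemmas}\label{S:Counting}

The first lemma is a crude form of the classical entropy estimate for $C^\rho$ functions \cite{KT}.

\begin{lem}\label{L:entropy}
Let $2\le\rho<\infty$ and $A\ge1$. There is a constant $K$ such that, for every $0<h<\frac12$, the set of $g\in\Diff^\rho(T)$ with $\|g\|_\rho\le A$ can be divided into at most
$$\exp\big(Kh^{-n}\log(1/h)\big)$$
classes, any two members of a class being $(\rho,h)$-close with constant $K$.
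\end{lem}

\begin{proof}
Lift $g$ to $\R^n$ so that $g(0)\in[0,1)^n$. At each point of $h\Z^n\cap[0,1]^n$, round the partial derivatives of $g$ of orders $0,\dots,\lfloor\rho\rfloor$ down to multiples of $h^\rho$. This gives $O(h^{-n})$ numbers, each with $O(h^{-\rho})$ possible values. If $g$ and $g'$ give the same numbers, then Taylor's formula at a nearby grid point shows that $|D^i(g-g')|=O(h^{\rho-i})$ on $[0,1]^n$ for $i=0,1,2$.
\end{proof}

The second lemma says that $\Psi$ cannot be small on a large set of labelings. Its proof uses the blowing-up phenomenon of Ahlswede, G\'acs and K\"orner \cite{AGK}. Let $\mu$ be the probability measure on $\{0,\dots,m\}$ which gives mass $1/(m^2+1)$ to each nonzero label.

\begin{lem}\label{L:blowup}
There is an $\eta>0$ with the following property. For every $S\ge1$ and every $\mathcal A\subseteq\{0,\dots,m\}^S$ with $\mu^{S}(\mathcal A)\ge e^{-\eta S}$, there are $\xi^0,\dots,\xi^m\in\mathcal A$ such that
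$$\Big|\sum_{c=1}^S\Psi\big(\xi^0(c),\dots,\xi^m(c)\big)\Big|\ge\eta S.$$
\end{lem}

\begin{proof}
Consider the following list of columns $(x^0,\dots,x^m)$. The first column is $(0,1,\dots,m)$. Next, for each $0\le a\le m$ and each $1\le i\le m$ with $i\neq a$, we include the column with $x^a=i$ and all other entries zero. There are $m^2+1$ columns in the list, and each nonzero label occurs exactly once in each position $a$.

Form a random matrix by choosing $S$ columns from the list, uniformly and independently. Each of its $m+1$ rows has law $\mu^S$. By ($\mathbf{P1}$) and ($\mathbf{P2}$), the expected sum of $\Psi$ over its columns is $\gamma S/(m^2+1)$.

Let $D$ be the Hamming distance to $\mathcal A$, and let $\overline D$ be its mean with respect to $\mu^S$. Changing one coordinate changes $D$ by at most $1$. So the bounded differences inequality \cite{McDiarmid} gives
$$\mu^S\{D\le\overline D-t\}\le e^{-2t^2/S}\qquad(t\ge0).$$
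Taking $t=\overline D$, we find that $\overline D\le\sqrt{\eta/2}\,S$.

Replace each row of the random matrix by a nearest element of $\mathcal A$. The expected number of altered columns is at most $(m+1)\overline D$. So the expected sum of $\Psi$ over the new columns has absolute value at least
$$\Big(\frac{|\gamma|}{m^2+1}-2(m+1)\sqrt{\eta/2}\,\max|\Psi|\Big)S.$$
For small $\eta$ this exceeds $\eta S$, and some outcome has the required property.
\end{proof}

% ----------------------------------------------------------------
\section{Relations among the foliated tori}\label{S:Relations}

We now combine the preceding results to prove the main proposition.

\begin{prop}\label{P:meager}
Let $L\ge1$, and let $N_1,\dots,N_L$ be nonzero integers. The set
$$R=\Big\{(\omega_1,\dots,\omega_L)\in\Omega^L\ :\ \sum_{\nu=1}^L N_\nu[\F_{\omega_\nu}]\in I\Big\}$$
is meager in $\Omega^L$.
\end{prop}

\begin{proof}
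{\em Step 1: relations and their types.} Let $(\omega_1,\dots,\omega_L)\in R$. By Lemmas \ref{L:chains} and \ref{L:cycle}, there is an identity
\begin{equation}\label{E:relation}
\sum_\nu N_\nu Z(\omega_\nu)-y-\partial'b'-\partial''b''=0\qquad\text{in }C^r_{m,n}.
\end{equation}
Here $y$, $b'$ and $b''$ are finite sums of symbols with signs, of bidegrees $(m,n)$, $(m+1,n)$ and $(m,n+1)$. The entries of $y$ are of class $C^s$ for some $s>r$.

Order the terms of $y$, $b'$ and $b''$, and expand the left side of \eqref{E:relation} without cancelling anything. We get a list of $(m,n)$-symbols with signs. Since $C^r_{m,n}$ is free, the list can be divided into pairs, each consisting of two symbols with opposite signs which represent the same singular simplex. By a {\em relation} we mean $y$, $b'$ and $b''$ together with such a pairing.

For each relation there is an integer $A\ge1$ with the following properties.
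\begin{itemize}
\item[$\mathbf{T1.}$] Every symbol in $b'$, in $b''$ or in the list has $|D\sigma|\le A$, and its entries satisfy $\|g\|_r\le A$.
\item[$\mathbf{T2.}$] The entries of the symbols in $y$ satisfy $\|g\|_{r+1/A}\le A$.
\item[$\mathbf{T3.}$] For every $i$, the $i$-th entries of two paired symbols agree on the $(1/A)$-neighborhood of the image of their common $i$-th trace.
\end{itemize}
A {\em type} consists of the numbers of terms of $y$, $b'$ and $b''$, their signs, the pairing of the positions in the list, and the integer $A$. There are countably many types. So it suffices to fix a type and show that the set $R'$ of points which admit a relation of this type is nowhere dense.

Suppose that $R'$ is dense in a nonempty open set. We may assume that this open set is defined by prescribing the labels of $\omega_1,\dots,\omega_L$ on the blocks before the $j_0$-th. Below, $j\ge j_0$ tends to infinity. Constants may depend on the type, but not on $j$.

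\medskip
{\em Step 2: a large set of nearby relations.} For each labeling $\xi$ of the $j$-th block, choose a point $(\omega_1(\xi),\dots,\omega_L(\xi))\in R'$ such that:
\begin{itemize}
\item every $\omega_\nu(\xi)$ has the prescribed labels on the blocks before the $j_0$-th;
\item $\omega_1(\xi)$ equals $\xi$ on the $j$-th block;
\item all other labels of the $\omega_\nu(\xi)$ on the blocks $j_0,\dots,j$ are zero.
\end{itemize}
This is possible by density. Choose also a relation $\mathcal R(\xi)$ of the fixed type for this point. The symbols and entries of any two of these relations correspond to each other by their positions.

Put $h=4^j\ell_j$. We divide the labelings $\xi$ into classes, so that any two relations in the same class satisfy the following conditions.
\begin{itemize}
\item[$\mathbf{C1.}$] Corresponding entries of $b'$ are $(r,h)$-close, and corresponding entries of $y$ are $(r+1/A,h)$-close, with a constant independent of $j$.
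\item[$\mathbf{C2.}$] Corresponding traces of symbols in the list are at uniform distance less than $1/(2A)$.
\end{itemize}
The number of entries is fixed. So by Lemma \ref{L:entropy}, condition ($\mathbf{C1}$) requires at most $\exp(Ch^{-n}\log(1/h))$ classes. By ($\mathbf{T1}$), the traces are uniformly Lipschitz. So by the Arzel\`a--Ascoli theorem, condition ($\mathbf{C2}$) multiplies the number of classes by a constant. Now
$$h^{-n}\log(1/h)\le j^2\,2^{-nj}S_j=o(S_j).$$
Hence, for large $j$, some class $\mathcal A$ has $\mu^{S_j}(\mathcal A)\ge e^{-\eta S_j}$. Choose $\xi^0,\dots,\xi^m\in\mathcal A$ as in Lemma \ref{L:blowup}.

\medskip
{\em Step 3: comparison of the relations.} We merge corresponding symbols of $\mathcal R(\xi^0),\dots,\mathcal R(\xi^m)$ into multisymbols. If the symbols are $(\sigma^a;g^a_1,\dots,g^a_p)$, $0\le a\le m$, then the merged multisymbol is $(\sigma^0;\bg_1,\dots,\bg_p)$. This operation commutes with all face maps. It produces sums of multisymbols $\mathbf y$, $\mathbf b'$, $\mathbf b''$ and
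$$\mathbf Z_\nu=Z\big(\omega_\nu(\xi^0),\dots,\omega_\nu(\xi^m)\big).$$

We claim that $\Phi$ takes the same value on two paired multisymbols
$$(\sigma^0;\bg_1,\dots,\bg_m)\qquad\text{and}\qquad(\sigma^0;\bar\bg_1,\dots,\bar\bg_m).$$
By ($\mathbf{T3}$), we have $g^a_i=\bar g^a_i$ on the $(1/A)$-neighborhood of the image of the trace $\sigma^a_i$. By ($\mathbf{C2}$), this set is also a neighborhood of the image of $\sigma^0_i=G_{i-1}\sigma^0$. This holds for all $a$ and $i$. So the two integrands in Definition \ref{D:Phi} agree near the image of $\sigma^0$, which proves the claim.

The signs and the pairing are the same for all $m+1$ relations. Therefore
$$\sum_\nu N_\nu\Phi(\mathbf Z_\nu)=\Phi(\mathbf y)+\Phi(\partial'\mathbf b')+\Phi(\partial''\mathbf b'').$$
By ($\mathbf{C1}$), the multisymbols in $\mathbf y$ are $(r+1/A,h)$-thin, and those in $\mathbf b'$ are $(r,h)$-thin. By Proposition \ref{P:cocycle}, the right side is
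$$O(h^{\delta+m/A})+O(h^{\delta+1})=O(h^{\delta+1/A}).$$

On the left side, we apply Lemma \ref{L:value}. For $\nu\ge2$, the labelings $\omega_\nu(\xi^a)$ agree on the $j$-th block as well, so $\Phi(\mathbf Z_\nu)=o(S_jt_j^m)$. By the choice of the $\xi^a$, we have $|\Phi(\mathbf Z_1)|\ge(\eta-o(1))S_jt_j^m$. Using \eqref{E:signal}, we conclude that for all large $j$
$$\frac\eta2\,2^{-kj}\ell_j^{\,\delta}\le C\,(4^j\ell_j)^{\delta+1/A}.$$
Since $\ell_j=2^{-j^2}$, this says that $2^{j^2/A}\le2^{O(j)}$, a contradiction.
\end{proof}

\begin{rem}\label{R:smooth}
The proof uses the fact that the $F_i$ are almost as rough as $C^r$ diffeomorphisms can be, so that a $C^r$ chain bounded by $\F_\omega$ cannot be much rougher. In class $C^\infty$, a bounding chain may be far rougher than its boundary, and the count in Step 2 gives nothing.
\end{rem}

% ----------------------------------------------------------------
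\section{Proofs of the main results and applications}\label{S:Consequences}

\subsection{The main results}

\begin{proof}[Proof of Theorem \ref{T:tori}]
We use the theorem of Kuratowski and Mycielski \cite[Theorem 19.1]{Kechris}. Given countably many meager sets $R_i\subseteq\Omega^{L_i}$, it provides a Cantor set $\Omega'\subseteq\Omega$ such that no tuple of distinct elements of $\Omega'$ lies in any $R_i$. Applying it to the sets of Proposition \ref{P:meager}, for all $L$ and all $N_1,\dots,N_L$, we obtain (1).

Parts (2) and (4), and the first statement of (3), are contained in Proposition \ref{P:easy}. The secondary characteristic numbers of a foliated bundle are integrals of expressions in the $2$-jets of its holonomy \cite{Bott}. So they depend continuously on $\omega$. They vanish on a dense set, hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
For each $\omega\in\Omega'$, choose an element of $\pi_k(\BG^r)$ with Hurewicz image $[\F_\omega]$. These elements generate a free abelian group $\Lambda$ of rank $2^{\aleph_0}$ which injects into $H_k(\BG^r)/I$. This proves the statements about $\BG$.

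The group $\pi_k(BO(n))$ is finitely generated. So the kernel $\Lambda_0$ of $\Lambda\to\pi_k(BO(n))$ is also free of rank $2^{\aleph_0}$. It lifts to $\pi_k(\FG^r_n)$, and this proves the statements about $\FG$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:GV}]
For $k\ge4$, apply Theorem \ref{T:main}. For $k=3$, the Godbillon--Vey homomorphism vanishes on the lift of $\Lambda_0$, by part (3) of Theorem \ref{T:tori}.
\end{proof}

\subsection{Measurable characteristic numbers}

Call a class $\alpha\in H^k(\BG^r;\R)$ {\em measurable} if $\langle\alpha,[\F_\omega]\rangle$ is a Borel function of $\omega$. This includes every characteristic number which is a pointwise limit of continuous functions of the holonomy.

\begin{cor}\label{C:Borel}
For any countable set of measurable classes, there are $2^{\aleph_0}$ pairwise non-cobordant $C^r$ foliations of $T^k$ on which each of these classes takes a constant value.
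\end{cor}

\begin{proof}
By Proposition \ref{P:easy}, each of the corresponding functions on $\Omega$ is invariant under changing finitely many labels. By the topological zero-one law \cite[Theorem 8.47]{Kechris}, a Borel subset of $\Omega$ with this invariance is meager or comeager. So all the functions are constant on a common comeager set. Add its complement to the meager sets used in the proof of Theorem \ref{T:tori}.
\end{proof}

\subsection{Foliations of closed manifolds}

We use Thurston's existence theorem \cite{ThHigh,ThOne} in the following form. Let $r$ be an integer. Suppose we are given a $C^r$ Haefliger structure on a closed manifold $M$, and a plane field whose normal bundle is isomorphic to that of the Haefliger structure. Then the Haefliger structure is homotopic to a $C^r$ foliation whose tangent field is homotopic to the given plane field.

\begin{cor}\label{C:manifolds}
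Let $r\ge2$ be an integer. Let $\F$ be a $C^r$ foliation of codimension $n$ on a closed connected oriented manifold $M$ of dimension $k\ge2n+1$. Then $M$ carries $2^{\aleph_0}$ foliations of class $C^r$ whose tangent fields are homotopic to that of $\F$, no two of which are cobordant, and none of which is cobordant to a foliation of class $C^s$ with $s>r$.
\end{cor}

\begin{proof}
For $z\in\Lambda_0$, compose the pinch map $M\to M\vee S^k$ with the map to $\BG^r$ given by $\F$ and $z$. The resulting Haefliger structure has the same normal bundle as $\F$, so Thurston's theorem applies. The class of the foliation so obtained is $[\F]$ plus the Hurewicz image of $z$. These classes are distinct modulo $I$, and at most one of them lies in $I$. Discard that one.
\end{proof}

\subsection{Diffeomorphism groups}

\begin{cor}\label{C:Diff}
Let $M$ be a closed connected oriented $n$-manifold, and let $2\le r<s\le\infty$. For every $m\ge n+1$, the cokernel of
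$$H_m\big(\Diff^s_+(M)\big)\to H_m\big(\Diff^r_+(M)\big)$$
contains a free abelian group of rank $2^{\aleph_0}$.
\end{cor}

\begin{proof}
Passing from the base of a flat $M$-bundle to its foliated total space defines a homomorphism $H_m(\Diff^\rho_+(M))\to H_{m+n}(\BG^\rho)$, natural in $\rho$. Embed the cube $Q=[-\frac18,\frac58]^n$ in $M$, preserving orientation, and extend the $F_i(\omega)$ by the identity. As in the proof of Proposition \ref{P:easy}, the fundamental class of $\Z^m$ is sent to $[\F_\omega]_Q=[\F_\omega]$. Now apply part (1) of Theorem \ref{T:tori}.
\end{proof}

In particular, for finite $r\ge2$, the group $\Diff^r_+(S^1)$ has nontrivial central extensions by $\mathbb Q$ which split over $\Diff^{r+1}_+(S^1)$.

% ----------------------------------------------------------------
\end{document}
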